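\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Root numbers of elliptic curves with a marked point]{On the distribution of root numbers of elliptic curves with a marked point}
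\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05, Secondary 11G40, 11N37}
\keywords{elliptic curve, root number, analytic rank, Liouville function}

\begin{abstract}
We prove that root numbers are equidistributed in the universal family $y^2+a_1xy+a_3y=x^3+a_2x^2$ of elliptic curves with a marked point, ordered by the naive height of this equation. We also show that $\gg X^{7/10}$ elliptic curves of conductor at most $X$ have even analytic rank at least $2$, and that $\gg X^{3/5}$ have odd analytic rank at least $3$. These results are unconditional. They come from counting cubic polynomials with local conditions and from a reciprocity formula for the root numbers of two curves with the same $2$-torsion.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The root number $w(E)$ of an elliptic curve $E/\bQ$ is expected to have mean zero in any algebraic family with multiplicative reduction along a divisor. We prove this for the universal elliptic curve with a marked point, written in Tate's normal form.

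Each pair $(E,P)$ with $P\in E(\bQ)$ and $2P\neq O$ has exactly one model
\begin{equation}\label{tate}
y^2+a_1xy+a_3y=x^3+a_2x^2,\qquad P=(0,0),
\end{equation}
in which the $a_i$ are integers, $a_3>0$, and no prime $p$ satisfies $p^i\mid a_i$ for all $i$. Let $\cT(X)$ be the set of these models with naive height $\max_i|a_i|^{12/i}\le X$. Then $|\cT(X)|\sim 4X^{1/2}/\zeta(6)$.

\begin{theorem}\label{main}
As $X\to\infty$,
\[
\frac{1}{|\cT(X)|}\sum_{E\in\cT(X)}w(E)\longrightarrow 0 .
\]
The same holds if the sum is restricted by finitely many congruence conditions on $(a_1,a_2,a_3)$.
\end{theorem}

Write $r_E$ for the analytic rank. Conjecturally, half of these curves have $r_E=1$ and half have $r_E=2$. We obtain the lower bound in this prediction.

\begin{corollary}\label{cor}
Asymptotically half of the curves in $\cT(X)$ have odd analytic rank, and half have even analytic rank at least $2$. In particular,
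\[
\liminf_{X\to\infty}\frac{1}{|\cT(X)|}\sum_{E\in\cT(X)}r_E\ \ge\ \frac32 .
\]
\end{corollary}

\begin{remark}
(1) The discriminant of \eqref{tate} is
\[
-a_3^2\,\bigl(a_2(a_1^2+4a_2)^2-a_1(a_1^2+36a_2)a_3+27a_3^2\bigr).
\]
The last factor is irreducible, and $w(E)$ involves the parity of its number of prime divisors. The usual approach to Theorem \ref{main} would therefore call for a Chowla-type estimate for this polynomial. We remove the factor instead, using a translation of the parameters that fixes it and moves $a_3$.

(2) The ordering matters. We do not prove equidistribution for all curves $y^2=x^3+Ax+B$ ordered by naive height. Nor do we prove it for the model $y^2+a_3y=x^3+a_2x^2+a_4x$ of Bhargava and Ho \cite{BH}, which orders the pairs $(E,P)$ differently.
\end{remark}

Our second result concerns the number of curves of higher analytic rank. Let $N_k(X)$ be the number of isomorphism classes of elliptic curves $E/\bQ$ of conductor at most $X$ with $r_E\ge k$ and $r_E\equiv k\pmod 2$.

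\begin{theorem}\label{count}
For all large $X$,
\[
N_2(X)\gg X^{7/10}\qquad\text{and}\qquad N_3(X)\gg X^{3/5}.
\]
The same bounds hold for the number of distinct $j$-invariants of these curves.
\end{theorem}

Watkins \cite{Wat} conjectures that $N_2(X)=X^{19/24+o(1)}$, so the first exponent is not expected to be sharp. The quadratic twists of Gouv\^ea and Mazur \cite{GM} give the exponent $1/4$. The largest earlier exponent that we know is $2/3$. It comes from the curves with two marked points \cite{BH} and gives no control of the parity. For $N_3(X)$, the twists of Rubin and Silverberg \cite{RS} give the exponent $1/6$.

Theorem \ref{main} is a special case of a result on general cubic equations. Identify $f=ax^3+bx^2+cx+d$ with $(a,b,c,d)$, and put
\[
f^*=dx^3+cx^2+bx+a,\qquad D(f)=b^2c^2-4ac^3-4b^3d-27a^2d^2+18abcd .
\]
Note that $D(f^*)=D(f)$. Let $Q(f)=ad\,D(f)$, and let $E_f$ be the curve $y^2=f(x)$. For real numbers $W,R\ge1$ and a bounded Jordan measurable set $\Omega\subset\bR^3$, let
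\[
\cB=\cB(W,R)=\Bigl\{f\in\bZ^4:\ 1\le a\le W,\ \ \Bigl(\frac{b}{WR},\frac{c}{WR^2},\frac{d}{WR^3}\Bigr)\in\Omega\Bigr\}.
\]

\begin{theorem}\label{box}
Fix $\Omega$ and a function $\psi:\bZ^4\to\bC$ that is periodic modulo some positive integer. As $R\to\infty$, uniformly for $W\ge1$,
\[
\sum_{f\in\cB,\ Q(f)\ne0}\psi(f)\,w(E_{f^*})=o(W^4R^6).
\]
\end{theorem}

The case $W=1$ gives Theorem \ref{main}. If $\Omega=[-1,1]^3$ and $W\to\infty$, then every elliptic curve over $\bQ$ eventually occurs, and the ratio $R$ of consecutive sides of the box may grow arbitrarily slowly.

Helfgott \cite{Hel} deduced equidistribution in one-parameter families with a multiplicative fibre from Chowla's conjecture and the squarefree conjecture; see also Desjardins \cite{Des}. This is unconditional when those conjectures are known for the relevant polynomials, as they are for binary forms of degree at most $3$. Bhargava and Shankar \cite{BS} obtained equidistribution on more than $55\%$ of all elliptic curves by pairing a curve with its twist by $-1$.

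We pair $E_f$ with $E_{f^*}$ instead. Green and Maistret \cite{GrM} used this pair in their work on the $2$-parity conjecture, and compared its local root numbers with local Selmer data by means of Hilbert symbols. Our Theorem \ref{recip} is a relative of their local formula, and we prove it directly. The idea of combining a rational point with a prescribed sign is that of \cite{GM}. The averaging over shifts below is van der Corput's, and the squarefree sieve follows Hooley's division of the primes into ranges.

Section \ref{counting} contains the sieve estimates and Section \ref{formula} the reciprocity formula. The results stated above are proved in Section \ref{distribution}. Throughout, $\lambda$ is the Liouville function, extended by $\lambda(-n)=\lambda(n)$ and $\lambda(0)=0$.

\section{Counting cubic polynomials}\label{counting}

We need to know that $Q(f)$ is rarely divisible by the square of a large prime. Given $W,R\ge1$, put
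\[
\tilde f(x)=\frac{f(Rx)}{WR^3}=\Bigl(\frac aW,\frac b{WR},\frac c{WR^2},\frac d{WR^3}\Bigr),
\]
so that $D(f)=W^4R^6D(\tilde f)$.

\begin{lemma}\label{large}
Let $\cK\subset\bR^4$ be a compact set on which $Q$ does not vanish, and let $L\ge2$. The number of $f\in\bZ^4$, irreducible over $\bQ$, with $\tilde f\in\cK$ and $p^2\mid D(f)$ for some prime $p>L$ is
\[
\ll_{\cK}\frac{W^4R^7}{L\log L}.
\]
\end{lemma}

\begin{proof}
We use the estimate of Davenport and Heilbronn (\cite[Proposition 1]{DH}, \cite[\S8.2]{BST}): uniformly in $p$, there are $O(Y/p^2)$ classes under $\GL_2(\bZ)$ of irreducible integral binary cubic forms with $|D|\le Y$ and $p^2\mid D$. Our polynomials therefore lie in $O(W^4R^6/(L\log L))$ classes. It remains to show that each class contains $O(R)$ of them.

Suppose that $f$ and $g$ are equivalent and that $\tilde f,\tilde g\in\cK$. The equivalence gives an integral matrix $(m_{ij})$ of determinant $\pm1$ whose M\"obius transformation takes the roots of $f$ to those of $g$. Then
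\[
\begin{pmatrix}m_{11}&m_{12}/R\\ Rm_{21}&m_{22}\end{pmatrix}
\]
takes the roots of $\tilde f$ to those of $\tilde g$. These roots range over a compact set of triples of distinct complex numbers. A M\"obius transformation is determined continuously by three points and their images, so the displayed matrix lies in a compact subset of $\PGL_2(\bC)$. Its determinant is $\pm1$, so its entries are bounded. This leaves $O(R)$ choices for $(m_{ij})$.
\end{proof}

\begin{lemma}\label{middle}
Let $M\ge3$ and let $L$ be large. Let $e\in\bZ$, let $F\in\bZ[t]$ have degree between $1$ and $5$, and suppose that $G=e\Res(F,F')$ satisfies $0<|G|\le L^{100}$. Suppose also that no prime $p>M$ has $p^2\mid e$ or $F\equiv0\pmod p$. Then the number of integers $|t|\le L$ such that $p^2\mid eF(t)$ for some prime $M<p\le L$ is
\[
\ll L\Bigl(\frac1M+\frac1{\log\log L}+\sum_{\substack{M<p\le\log L\\ p\mid G}}\frac1p\Bigr).
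\]
\end{lemma}

\begin{proof}
If $p\nmid G$, then Hensel's lemma confines $t$ to at most five classes modulo $p^2$, which gives $O(L/p^2+1)$ values. If $p\mid G$, then $p^2\nmid e$ forces $p\mid F(t)$, which gives $O(L/p)$ values. Now sum over $p$, noting that $G$ has $O(\log L/\log\log L)$ prime divisors larger than $\log L$.
\end{proof}

\subsection{In weighted boxes}
Choose $C\ge2$ with $\Omega\subset[-C,C]^3$, and let $\cB_0\supset\cB$ be the box attached to this cube. Put
\[
V=W^4R^6,\qquad L=CWR^3 .
\]
Implied constants may depend on $\Omega$. In statements about these boxes, $o(\cdot)$ refers to $R\to\infty$ and is uniform in $W\ge1$.

\begin{proposition}\label{sieve1}
\begin{enumerate}
\item For fixed $M\ge3$, the number of $f\in\cB_0$ with $p^2\mid Q(f)$ for some prime $p>M$ is $O(V/M)+o(V)$.
\item For a fixed prime $p$ and fixed $k\ge1$, the number of $f\in\cB_0$ with $p^{6k}\mid Q(f)$ is $O(V/p^k)+o(V)$.
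\end{enumerate}
\end{proposition}

\begin{proof}
For given $(a,b,c)$ we have $Q(f)=aF(d)$, where
\[
F(t)=-27a^2t^3+(18abc-4b^3)t^2+(b^2c^2-4ac^3)t .
\]

(1) For the primes $p\le L$ we use Lemma \ref{middle} with $e=a$. If $p>3$ and $F\equiv0\pmod p$, then $p\mid a$ and $p\mid b$, and in particular $p\le W$. Hence the triples $(a,b,c)$ with $p^2\mid a$ or $F\equiv0\pmod p$ for some $p>M$ form a proportion $O(1/M)$.

At $(b,c)=(0,1)$ we have $F=-27a^2t^3-4at$. So for each $a$, the polynomial $G=a\Res(F,F')$ in $b$ and $c$ is nonzero, and it is nonzero modulo every prime $p\nmid 6a$. It follows that $G=0$ for a proportion $o(1)$ of the triples. Since $\log L\ll WR$, and since $p\mid a$ for a proportion at most $1/p$, each prime $p\le\log L$ divides $G$ for a proportion $O(1/p)$ of the triples. Summing Lemma \ref{middle} over $(a,b,c)$ gives $O(V/M)+o(V)$.

For the primes $p>L$, fix a small $\eta>0$. Discard the $f$ with $a<\eta W$ or $|d|<\eta WR^3$, and then those with $|D(\tilde f)|<\eta^4$. This removes $O(\eta V)+o(V)$ polynomials. For the last condition, this holds because $D(\tilde f)$ is quadratic in $d/(WR^3)$ with leading coefficient at least $27\eta^2$ in absolute value. The remaining $\tilde f$ lie in a compact set, depending on $\eta$, on which $Q\ne0$.

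If a remaining $f$ is reducible, it has a root $n/a$ with $n\in\bZ$ and $n\ll_\eta WR$. As $(a,b,c,n)$ determines $d$, there are $O_\eta(W^4R^4)$ such $f$. If $f$ is irreducible and $p^2\mid Q(f)$ with $p>L$, then $p\nmid ad$, so $p^2\mid D(f)$. By Lemma \ref{large} there are $O_\eta(W^3R^4)$ such $f$. Since $\eta$ is arbitrary, the primes $p>L$ contribute $o(V)$.

(2) We have $p^k\mid a$ for a proportion at most $p^{-k}$ of the $a$. Suppose that $p^k\nmid a$ and $p^{6k}\mid Q(f)$. Then $\ord_pF(d)\ge5k+1$, while the leading coefficient of $F$ has valuation at most $2k+1$. So $\ord_p(d-t_0)\ge k$ for one of the three roots $t_0\in\overline{\bQ}_p$ of $F$. Thus $d$ lies in at most three classes modulo $p^k$.
\end{proof}

\subsection{With square values}\label{squares}
We now work near
\[
f_0=x(x-1)(x-4)+1=x^3-5x^2+4x+1,\qquad Q(f_0)=257 .
\]
Fix $r\in\{1,2\}$, a positive multiple $m$ of $6$, and a closed ball $\cK\subset\bR^4$ centred at $f_0$ on which $Q\neq0$. To integers $a,d,u,z\equiv1\pmod{12m}$ attach
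\begin{equation}\label{lagrange}
f=a\,x(x-1)(x-4)+d\,\frac{(x-1)(x-4)}4-u^2\,\frac{x(x-4)}3+z^r\,\frac{x(x-1)}{12}.
\end{equation}
The parameters $(1,1,1,1)$ give $f_0$, so $f$ is integral and $f\equiv f_0\pmod m$. Its outer coefficients are $a$ and $d$, and
\[
f(1)=u^2,\qquad f(4)=z^r .
\]
Let $\cF_r(T)$ be the set of these $f$ with $u,z>0$ and $a,d,u^2,z^r\in[T,(1+\eta)T]$. Here $\eta\in(0,1)$ is fixed and small enough that $f/T\in\cK$. Implied constants may depend on $m$, $\cK$ and $\eta$. We have
\[
|\cF_r(T)|\asymp T^{5/2+1/r}.
\]

\begin{proposition}\label{sieve2}
Let $\kappa\in\{\pm1\}$. For large $T$, there are $\gg T^{5/2+1/r}$ polynomials $f\in\cF_r(T)$ such that $Q(f)$ is squarefree and $\lambda(ad)=\kappa$.
\end{proposition}

\begin{proof}
Put $Z=|\cF_r(T)|$. Since $f\equiv f_0\pmod 6$, the integer $Q(f)$ is prime to $6$. For given $(d,u,z)$, write $Q(f)=dF(a)$. Then $F$ has degree $5$ and leading coefficient $144$, the discriminant of $x(x-1)(x-4)$.

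The polynomial $D$ is irreducible, and $(a,d,f(1),f(4))$ is a system of linear coordinates on the space of cubics. By Gauss's lemma, $aD$ has no repeated factor in $\bQ(d,f(1),f(4))[a]$. Hence $G=d\Res(F,F')$ is a nonzero polynomial in $d,f(1),f(4)$, and so also in $d,u,z$. Its coefficients lie in $\bZ[1/6]$.

Consequently $G=0$ for a proportion $o(1)$ of the triples $(d,u,z)$, and each prime $5\le p\le\log 2T$ divides $G$ for a proportion $O(1/p)$. Also, $p^2\mid d$ for a proportion $O(p^{-2})$. By Lemma \ref{middle} with $e=d$ and $L=2T$, the number of $f$ with $p^2\mid Q(f)$ for some $M<p\le2T$ is $O(Z/M)+o(Z)$.

A prime $p>2T$ does not divide $ad$. Every $f\in\cF_r(T)$ is irreducible, because $f\equiv x^3+x^2+1\pmod2$. By Lemma \ref{large} with $W=T$ and $R=1$, the primes $p>2T$ account for $O(T^3/\log T)=o(Z)$ polynomials. Therefore
\begin{equation}\label{tail}
|\{f\in\cF_r(T):p^2\mid Q(f)\text{ for some }p>M\}|=O(Z/M)+o(Z).
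\end{equation}

For $p\ge5$, let $\delta_p$ be the proportion of $(a,d,u,z)$ modulo $p^2$ with $p^2\mid Q(f)$. Separating the cases $p\nmid G$, $p\mid G$ and $p^2\mid d$ as above gives $\delta_p\ll p^{-2}$. The class $(1,1,1,1)$ shows that $\delta_p<1$. So $\delta=\prod_{p\ge5}(1-\delta_p)$ is positive.

For fixed $M$, the condition that $p^2\nmid Q(f)$ for all $p\le M$ defines a union of residue classes of $(a,d,u,z)$. It holds for at least $(\delta-o(1))Z$ polynomials. On each class the sum of $\lambda(ad)$ is $o(Z)$, by the prime number theorem for arithmetic progressions applied to the variable $a$. So $\lambda(ad)=\kappa$ for at least $(\delta/2-o(1))Z$ of these polynomials. We conclude by taking $M$ large in \eqref{tail}.
\end{proof}

\section{The reciprocity formula for root numbers}\label{formula}

Scaling both coordinates by $a$ gives $E_f$ the Weierstrass model
\begin{equation}\label{weier}
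y^2=x^3+bx^2+acx+a^2d,\qquad \Delta=16a^2D(f).
\end{equation}
Recall that $w(E)=\prod_vw_v(E)$, where $w_\infty=-1$. The local root number $w_p$ is $1$ for good or nonsplit multiplicative reduction, and $-1$ for split multiplicative reduction \cite{Roh}. For every $p$, including $2$ and $3$, it is a locally constant function of the coefficients of a nonsingular Weierstrass equation over $\bQ_p$ (see \cite{Hel} and \cite[\S3]{DD}).

\begin{theorem}\label{recip}
For each place $v$ of $\bQ$ there is a locally constant function
$\varphi_v:\{f\in\bQ_v^4:Q(f)\ne0\}\to\{\pm1\}$ with the following properties.
\begin{enumerate}
\item If $p$ is odd, $f\in\bZ_p^4$ and $p^2\nmid Q(f)$, then $\varphi_p(f)=1$.
\item $\varphi_\infty(f)=(-1)^n$, where $n$ is the number of real roots $\theta<0$ of $f$ with $f'(\theta)<0$.
\item For every $f\in\bZ^4$ with $Q(f)\ne0$,
\begin{equation}\label{eq:recip}
w(E_f)\,w(E_{f^*})=\lambda(ad)\prod_v\varphi_v(f).
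\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\theta$ be the class of $x$ in the \'etale algebra $K_v=\bQ_v[x]/(f)$. Both $\theta$ and $f'(\theta)$ are invertible, because $Q(f)\neq0$. Let $\beta_v(f)$ be the product of the quadratic Hilbert symbols $(\theta,f'(\theta))$ over the fields that are factors of $K_v$. Define
\[
\varphi_p(f)=(-1)^{\ord_p(ad)}\,w_p(E_f)\,w_p(E_{f^*})\,\beta_p(f),\qquad \varphi_\infty(f)=\beta_\infty(f).
\]
Property (2) is then immediate. For $f\in\bZ^4$, Hilbert reciprocity in each factor of $\bQ[x]/(f)$ gives $\prod_v\beta_v(f)=1$. This proves (3).

If $g$ is close to $f$, the implicit function theorem gives a root $\theta_g\in K_v$ of $g$ close to $\theta$. It generates $K_v$. The ratios $\theta_g/\theta$ and $g'(\theta_g)/f'(\theta)$ are close to $1$, so they are squares. Thus $\beta_v$ is locally constant, and so is $\varphi_v$.

It remains to prove (1). Differentiating $f(x)=x^3f^*(1/x)$ gives $f'(\theta)=-\theta\,(f^*)'(1/\theta)$. Since $(\theta,-\theta)=1$, we get $\beta_p(f)=\beta_p(f^*)$, and hence $\varphi_p(f)=\varphi_p(f^*)$. So we may assume that $p\nmid a$. In odd residue characteristic, the Hilbert symbol of two units is $1$, and the symbol of a unit with a uniformizer is the quadratic character of the unit. There are three cases.

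\emph{Case 1: $p\nmid dD(f)$.} Both curves have good reduction, and $\theta$ and $f'(\theta)$ are units. So $\varphi_p(f)=1$.

\emph{Case 2: $p\,\|\,d$ and $p\nmid D(f)$.} Here $D(f)\equiv c^2(b^2-4ac)\pmod p$, so $p\nmid c$. The curve $E_f$ has good reduction. The model \eqref{weier} for $E_{f^*}$ reduces to $y^2=x^2(x+c)$, so $w_p(E_{f^*})=-\bigl(\frac cp\bigr)$.

The element $f'(\theta)$ is a unit. The element $\theta$ is a unit except in the factor $\bQ_p$ that belongs to the simple root $0$ modulo $p$. In that factor $\theta$ is a uniformizer and $f'(\theta)\equiv c$. Hence $\beta_p(f)=\bigl(\frac cp\bigr)$. Since $\ord_p(ad)=1$, we get $\varphi_p(f)=1$.

\emph{Case 3: $p\,\|\,D(f)$ and $p\nmid d$.} A triple root modulo $p$ would force $p^2\mid D(f)$. So
\[
f\equiv a(x-\rho)^2(x-\sigma),\qquad f^*\equiv a(1-\rho x)^2(1-\sigma x)\pmod p
\]
with distinct $\rho,\sigma\in\bF_p^\times$. Both reductions are nodal. The squares of the tangent slopes at the nodes are $a(\rho-\sigma)$ and $a\rho(\rho-\sigma)$ respectively. Therefore $w_p(E_f)w_p(E_{f^*})=\bigl(\frac\rho p\bigr)$.

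By Hensel's lemma, $f=a(x-s)g(x)$ over $\bZ_p$, with $s\equiv\sigma$ and $g\equiv(x-\rho)^2$ monic. The discriminant of $g$ has valuation $1$. So $K_p$ is the product of $\bQ_p$ and a ramified quadratic field. In the first factor, $\theta$ and $f'(\theta)$ are units. In the second, $\theta$ reduces to $\rho$, and $f'(\theta)=a(\theta-s)g'(\theta)$ is a uniformizer because $g'(\theta)^2$ is the discriminant of $g$. Hence $\beta_p(f)=\bigl(\frac\rho p\bigr)$ and $\varphi_p(f)=1$.
\end{proof}

\section{The distribution of root numbers and analytic ranks}\label{distribution}

We use the following theorem of Matom\"aki, Radziwi{\l}{\l} and Tao \cite[Theorem 1.1]{MRT}: as $H\to\infty$, uniformly for $L\ge H$,
\begin{equation}\label{mrt}
\sum_{1\le k\le H}\Bigl|\sum_{1\le n\le L}\lambda(n)\lambda(n+k)\Bigr|=o(HL).
\end{equation}
We also use the theorem of Gross--Zagier and Kolyvagin \cite{GZ,Kol}, which applies to every $E/\bQ$ by modularity \cite{BCDT}:
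\begin{equation}\label{gzk}
\text{if } r_E\le1,\text{ then }\operatorname{rank}E(\bQ)=r_E .
\end{equation}

\begin{lemma}\label{corr}
For fixed distinct integers $h$ and $h'$,
\[
\sum_{f\in\cB_0}\lambda(f(h))\lambda(f(h'))=o(V).
\]
\end{lemma}

\begin{proof}
Fix $a$ and $b$. The difference $k=f(h')-f(h)$ does not depend on $d$, and it is an injective function of $c$. It satisfies $|k|\le H$ for some $H\asymp WR^2$. Note that $H\to\infty$ and $H=o(L)$.

As $d$ runs over $[-L,L]$, the value $f(h)$ runs over a translate of this interval by $O(H)$. Since $\lambda$ is even, the sum over $d$ equals
\[
2\sum_{1\le n\le L}\lambda(n)\lambda(n+|k|)+O(H).
\]
By \eqref{mrt}, with the trivial bound for $k=0$, the sum over $c$ and $d$ is $o(HL)$. There are $O(W^2R)$ pairs $(a,b)$, and $W^2R\cdot HL\asymp V$.
\end{proof}

\subsection{Proof of Theorem \ref{box}}
We may assume that $|\psi|\le1$. Let $\epsilon>0$. By Proposition \ref{sieve1}, we can fix $M\ge3$ and then $k$ so that all but $\epsilon V+o(V)$ of the $f\in\cB_0$ satisfy
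\[
p^2\nmid Q(f)\ \text{ for all } p>M,\qquad p^{6k}\nmid Q(f)\ \text{ for all }p\le M .
\]
For $p\le M$, define $\Phi_p$ on $\bZ_p^4$ to be $\varphi_p$ where $p^{6k}\nmid Q(f)$, and $0$ elsewhere. This is a locally constant function on a compact group. Hence $\Phi=\psi\prod_{p\le M}\Phi_p$ is periodic on $\bZ^4$ modulo an integer $q$ that is independent of $W$ and $R$.

For $f\in\cB$ with $Q(f)\ne0$, put
\[
U(f)=\Phi(f)\,\varphi_\infty(f)\,\lambda(a)\,w(E_f),
\]
and put $U(f)=0$ for all other $f\in\bZ^4$. By Theorem \ref{recip}, the sum in Theorem \ref{box} equals $S+O(\epsilon V)+o(V)$, where
\[
S=\sum_{f\in\bZ^4}U(f)\lambda(f(0)).
\]
It suffices to show that $S=o(V)$.

Let $h$ be a fixed positive multiple of $q$, and write $f_h(x)=f(x+h)$. We claim that
\begin{equation}\label{invariance}
\sum_{f\in\bZ^4}|U(f_h)-U(f)|=o(V).
\end{equation}
The translation preserves $\Phi(f)$, $a$, $D(f)$ and the isomorphism class of $E_f$. So $U(f_h)\ne U(f)$ is possible in only two situations.

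In the first, exactly one of $f$ and $f_h$ lies in $\cB$. Then the last three coordinates of $\tilde f$ lie within $O_h(1/R)$ of the boundary of $\Omega$. There are $o(V)$ such $f$, because $\Omega$ is Jordan measurable.

In the second, both lie in $\cB$, and either $f(0)f(h)=0$ or $\varphi_\infty(f_h)\ne\varphi_\infty(f)$. By Theorem \ref{recip}(2), $f$ then has a root in $[0,h]$. This forces $d\ll_hWR^2$, so there are $O_h(V/R)$ such $f$. This proves \eqref{invariance}.

The map $f\mapsto f_h$ permutes $\bZ^4$, and $f_h(0)=f(h)$. So \eqref{invariance} gives
\[
S=\sum_fU(f_h)\lambda(f(h))=\sum_fU(f)\lambda(f(h))+o(V).
\]
Fix $J\geq1$ and average over $h=q,2q,\dots,Jq$. Since $|U|\le1$, the Cauchy--Schwarz inequality yields
\[
|S|\le|\cB_0|^{1/2}\Biggl(\sum_{f\in\cB_0}\Bigl|\frac1J\sum_{j=1}^J\lambda(f(jq))\Bigr|^2\Biggr)^{1/2}+o(V).
\]
When the square is expanded, the diagonal terms contribute $O(V/J)$. The other terms contribute $o(V)$ by Lemma \ref{corr}. Thus $S=O(V/\sqrt J)+o(V)$, and $J$ is arbitrary. \qed

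\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
In the coordinates $x/a_3$ and $(2y+a_1x+a_3)/a_3$, equation \eqref{tate} becomes
\[
y^2=4a_3x^3+(a_1^2+4a_2)x^2+2a_1x+1 .
\]
This is $E_{f^*}$ for $f=(1,\,2a_1,\,a_1^2+4a_2,\,4a_3)$. Take $W=1$, $R=X^{1/12}$ and
\[
\Omega=\{(2s_1,\ s_1^2+4s_2,\ 4s_3):\ |s_1|,|s_2|\le1,\ 0<s_3\le1\}.
\]
The map $(a_1,a_2,a_3)\mapsto f$ is injective. A function of $(a_1,a_2,a_3)$ that is periodic modulo $m$, extended by zero off the image, is periodic modulo $8m$ as a function of $(b,c,d)$. By Theorem \ref{box}, the sum of $w(E)$ over the nonsingular equations \eqref{tate} of height at most $X$, with $a_3>0$ and in any fixed residue class, is $o(X^{1/2})$.

The minimality condition at the primes $p\le M$ is a congruence condition. If it fails at a prime $p>M$, then $p^3\mid a_3$. This happens for $O(X^{1/2}/M^2)$ triples in all. Letting $M\to\infty$ proves Theorem \ref{main}. The same sieve gives $|\cT(X)|\sim4X^{1/2}\prod_p(1-p^{-6})$.

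The point $(0,0)$ has infinite order on $y^2+y=x^3+x^2$, the curve of conductor $43$. So for each $n\ge1$, the condition $nP=O$ confines $(a_1,a_2,a_3)$ to a proper subvariety. By Mazur's theorem \cite{Maz}, a rational torsion point has order at most $12$. Hence $P$ has infinite order for all but $o(X^{1/2})$ members of $\cT(X)$. For these curves \eqref{gzk} gives $r_E\ge1$. Since $w(E)=(-1)^{r_E}$, Corollary \ref{cor} follows from Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{count}}
We use the family of Section \ref{squares}. Choose $m$ so that $\varphi_2$ is constant on $f_0+m\bZ_2^4$. Choose $\cK$ so that $\varphi_\infty$ is constant on it and every member is positive at $1$ and negative at $2$. This is possible because $f_0(1)=1$ and $f_0(2)=-3$.

Let $\cG$ be the set of $f\in\cF_r(T)$ such that $Q(f)$ is squarefree and $\lambda(ad)=-\varphi_2(f_0)\varphi_\infty(f_0)$. By Proposition \ref{sieve2} and Theorem \ref{recip},
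\begin{equation}\label{opposite}
|\cG|\gg T^{5/2+1/r},\qquad w(E_f)\,w(E_{f^*})=-1\quad\text{for all }f\in\cG .
\end{equation}

\begin{lemma}\label{rank}
For $T>1$ and $f\in\cG$, both $E_f(\bQ)$ and $E_{f^*}(\bQ)$ have rank at least $r$.
\end{lemma}

\begin{proof}
As $f$ is irreducible, $K=\bQ[x]/(f)=\bQ(\theta)$ is a field and neither curve has a rational point of order $2$. The $2$-descent homomorphisms to $K^\times/K^{\times2}$ are
\[
(x,y)\mapsto a(x-\theta)\ \text{ on }E_f(\bQ),\qquad (x,y)\mapsto d(x-\theta^{-1})\ \text{ on }E_{f^*}(\bQ).
\]
It suffices to show that each image has dimension at least $r$ over $\bF_2$. Both curves contain $(1,u)$. If $r=2$, then $E_f$ also contains $(4,z)$, and $E_{f^*}$ contains $(1/4,z/8)$.

Let $x_0$ be the first coordinate of one of these points of $E_f$, and let $p$ be a prime dividing $a$. Then $p\ge5$, $p\,\|\,a$ and $p\nmid D(f)$. Since $D(f)\equiv b^2(c^2-4bd)\pmod p$, the reduction of $f$ is a quadratic with two distinct roots in $\overline{\bF}_p$. One of them differs from $x_0$. It lifts to a root of $f$ in an unramified extension of $\bQ_p$, and under the resulting embedding of $K$ the element $a(x_0-\theta)$ has valuation $1$. So it is not a square. The same argument applies to $E_{f^*}$, with a prime dividing $d$.

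For $r=2$ we must also consider the product of the two images. On either curve it is $(\theta-1)(\theta-4)$ modulo squares. This is negative at a root of $f$ in the interval $(1,2)$, so it is not a square.
\end{proof}

\begin{lemma}\label{distinct}
For $f\in\cG$, the curves $E_f$ and $E_{f^*}$ are semistable at the odd primes and have conductor $O(T^5)$. Each isomorphism class occurs as $E_f$ or $E_{f^*}$ for only $O(1)$ members $f$ of $\cG$.
\end{lemma}

\begin{proof}
We treat $E_f$; the argument for $E_{f^*}$ is the same. Since $aD(f)$ is odd and squarefree, \eqref{weier} is a global minimal model. The reduction at the primes dividing $aD(f)$ is multiplicative, as shown in the proof of Theorem \ref{recip}. The conductor divides $\Delta$, and hence it divides $16aD(f)$, which is $O(T^5)$.

Suppose that $E_f\cong E_g$ with $f,g\in\cG$. The minimal discriminants agree. The positive integer $a$ is the product of the primes of exponent $2$ in $\Delta$, so $f$ and $g$ have the same leading coefficient. The two minimal models \eqref{weier} have no $xy$ or $y$ term, so they differ by a translation $x\mapsto x+n$ with $n\in\bZ$.

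Modulo a prime $p\mid a$, both models have their node at $x=0$, and so $p\mid n$. Hence $a\mid n$. Comparing the coefficients of $x^2$ gives $n\ll T$. Since $a\ge T$, there are $O(1)$ choices for $n$, and $n$ determines $g$.
\end{proof}

By \eqref{opposite}, for each $f\in\cG$ one curve $E\in\{E_f,E_{f^*}\}$ has $w(E)=(-1)^{r+1}$. By Lemma \ref{rank} and \eqref{gzk}, we have $r_E\ge r$. The parity of $r_E$ then gives $r_E\ge r+1$. Take $T$ to be a small constant multiple of $X^{1/5}$. Lemma \ref{distinct} yields
\[
N_{r+1}(X)\gg X^{\frac12+\frac1{5r}},
\]
and the exponent is $7/10$ for $r=1$ and $3/5$ for $r=2$.

Finally, these curves have nonintegral $j$-invariants. So two of them with the same $j$-invariant are quadratic twists of each other. Both are semistable at the odd primes, which restricts the twist to $\pm1,\pm2$. Thus each $j$-invariant belongs to at most four of our isomorphism classes. \qed

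\end{document}
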